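# Stability of symplectic curve configurations without gauge theory or inflation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dorfmeister, Li and Wu proved that, in a closed symplectic 4-manifold with $b^+=1$, a configuration of symplectic surfaces survives up to smooth isotopy any deformation of the symplectic form after which its components have positive area. We give a short proof that uses no Seiberg–Witten theory, no inflation and no "deformation implies isotopy" theorem. The required symplectic forms come from the Hahn–Banach theorem.

## 1. Introduction

Throughout, $M$ is a closed connected 4-manifold, and homology is identified with cohomology by Poincaré duality. A *configuration* in $(M,\omega)$ is a finite union $V=\bigcup V_i$ of distinct closed connected embedded symplectic surfaces, all holomorphic for one $\omega$-compatible almost complex structure. Distinct components then meet in finitely many points. Tangencies and triple points are allowed.

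**Theorem 1** (Dorfmeister–Li–Wu). *Let $b^+(M)=1$, and let $\omega_t$, $0\le t\le1$, be a smooth path of symplectic forms. Let $V$ be a configuration in $(M,\omega_0)$ with $\int_{V_i}\omega_1>0$ for all $i$. Then there is a diffeomorphism $\psi$, isotopic to the identity, such that $\psi(V)$ is a configuration in $(M,\omega_1)$.*

Such a $\psi$ preserves homology classes, incidences and local intersection multiplicities. So $\psi(V)$ realizes the same labelled graph as $V$, and Theorem 1 gives the full statement of [DLW, Theorem 1.3].

### Earlier proofs

The proof in [DLW] extends work of Biran [Bi] and Dorfmeister–Li [DL] on a single surface. It has four stages.

1. Taubes's theorem [Ta] and Seiberg–Witten wall crossing [LL] produce holomorphic curves in large classes.
2. A relative genericity theory and a case analysis of degenerations yield an embedded such curve, which is then made orthogonal to $V$.
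3. Inflation along these curves changes the class of the symplectic form.
4. McDuff's deformation-to-isotopy theorem [M2], itself proved by Taubes's theory and inflation in families, supplies the isotopy.

McDuff and Opshtein [MO] treat orthogonal crossings in blow-ups of rational and ruled manifolds by inflating along nodal curves. An inflation lemma preserving a given tame almost complex structure is proved in [CPP]. All the proofs of Theorem 1 that I know use Taubes's theorem and inflation.

### The new proof

We replace all four stages by one criterion, applied at each point of a path of almost complex structures. A *$J$-curve* means a somewhere injective $J$-holomorphic map from a closed connected Riemann surface. A 2-form *tames* $J$ if it is positive on every complex line. A closed taming form is symplectic.

**Theorem 2.** *Let $b^+(M)=1$, and let $J$ be compatible with a symplectic form $\omega$. Suppose that $a\in H^2(M;\mathbb R)$ satisfies $a^2>0$, $a\cdot[\omega]>0$, and $a\cdot\Sigma>0$ for every $J$-curve $\Sigma$ with $\Sigma^2<0$. Then $a$ contains a form taming $J$.*

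Criteria of this Nakai–Moishezon type have a history. For Kähler surfaces they are due to Buchdahl [Bu] and Lamari [La]. The almost Kähler version is Question 1.4 of [LZ]; see [LZ, Zh] for special cases and [WWZ, Theorem 5.1] for a related statement.

The plan of our proof of Theorem 2 comes from two recent papers of OpenAI [O1, O2]. It consists of Sullivan's duality [Su], an angle estimate obtained from a smoothed self-intersection number, closedness of the current weighted by its density, and regularity of integral cycles. In [O2] it gives a taming criterion on hypersymplectic manifolds. We use no result of those papers and prove Theorem 2 in full.

Two things are new here.

* **The deduction of Theorem 1 from the criterion** (§4). No auxiliary curve has to be constructed or positioned, and irrational classes need no separate treatment.
* **Two shortcuts in the proof of the criterion** (§2). We pass to an *extreme* current. Its density is then constant, so no decomposition by density levels is needed. We also use that the current is a stationary varifold. The remainder term of the monotonicity formula then replaces the analysis of tangent measures.

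### Results we quote

Besides the theorems of Hahn–Banach, Krein–Milman and Moser, we use the following. None of them involves gauge theory.

**(H) Heat kernel** [BGV, §2.5]. On a closed Riemannian 4-manifold, fix $r_0\le1$ smaller than the injectivity radius. Put $\rho=\operatorname{dist}(x,y)$. For $\rho<r_0$, let $\Pi$ be parallel transport from $x$ to $y$ along the shortest geodesic. For $0<t\le1$, the kernel of $e^{-t\Delta}$ on 2-forms satisfies
$$K_t(y,x)=(4\pi t)^{-2}e^{-\rho^2/4t}\big(\Pi+O(t+\rho^2)\big)+O(t)$$
when $\rho<r_0$, and $K_t(y,x)=O(t)$ otherwise.

**(A) Rectifiability** [Al, 5.5], [Si, Theorem 42.4]. A stationary 2-varifold in a closed Riemannian manifold, with positive 2-density almost everywhere, is rectifiable. That is, its weight is $\Theta\,\mathcal H^2|_S$ for a countably 2-rectifiable set $S$, and it is carried by the tangent planes of $S$. (The Euclidean statement applies after an isometric embedding.)

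**(R) Regularity** [RT]. Let $J$ be compatible with a symplectic form on $M$. An integer-multiplicity rectifiable 2-cycle whose oriented tangent planes are almost everywhere complex lines is a finite sum of $J$-curves with positive integer coefficients.

**(T) Transversality and adjunction** [W1, §4.1], [MS, Appendix E]. A $J$-curve $\Sigma$ of genus $g$ has index $2(c_1(\Sigma)+g-1)$. It satisfies $\Sigma^2\ge c_1(\Sigma)+2g-2$, with equality exactly when it is embedded.

Given an open set $U$, a compatible $J$ has arbitrarily small compatible perturbations, equal to $J$ outside $U$, for which every curve meeting $U$ is Fredholm regular and so has index $\ge0$. When $U=M$ we call the result *generic*. Generic structures for $\omega_0$ and $\omega_1$ can be joined by a smooth path of $\omega_t$-compatible structures all of whose curves have index $\ge-1$, hence $\ge0$ by parity.

**(E) Exceptional spheres** [M1, §3], [W2, Theorem B]. The set of classes of symplectically embedded spheres of square $-1$ is constant along a path of symplectic forms.

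The deepest of these inputs is (R). It is a regularity statement about a cycle that is already given, and it does not involve $b^+$ or cohomology classes. A theorem of this type is also one step in Taubes's proof [Ta, §6], on which the earlier proofs rest.

## 2. Extreme positive cycles

In this section $b^+$ is arbitrary. Let $J$ be compatible with $\omega$, and use the metric $\omega(\cdot,J\cdot)$ to identify bivectors with 2-forms. Let $P\to M$ be the compact bundle of complex tangent lines. We write a line as a unit bivector $\ell=e\wedge Je$. Then $\omega(\ell)=1$, and the self-dual part of $\ell$ is $\ell^+=\omega/2$.

A *positive cycle* is a finite nonnegative Borel measure $\lambda$ on $P$ such that
$$\int d\beta(\ell)\,d\lambda=0\quad\text{for every smooth 1-form }\beta .$$
Its class $[\lambda]\in H^2(M;\mathbb R)$ is defined by $[\alpha]\cdot[\lambda]=\int\alpha(\ell)\,d\lambda$ for closed $\alpha$. In particular, $[\omega]\cdot[\lambda]$ is its mass. The positive cycles of mass one form a weak-$*$ compact convex set $\mathcal K$.

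**Proposition 3.** *If $\lambda$ is an extreme point of $\mathcal K$, then either $[\lambda]^2\ge0$, or $[\lambda]$ is a positive linear combination of classes of $J$-curves.*

*Proof.* Let $\mu$ be the projection of $\lambda$ to $M$. For points $(x,\ell)$ and $(y,m)$ of $P$, let $\rho$ and $\Pi$ be as in (H). The operator $\nabla$ acts in the variable $y$, and $\perp$ denotes the component normal to $m$. For $\rho<r_0$, put
$$\delta=|\Pi\ell-m|,\qquad \nu=|(\nabla\rho)^\perp| ,$$
where $\nu$ is used only for $\rho>0$. Constants are independent of the points and of the scale $r\in(0,r_0]$.

For a vector field $X$, let $\operatorname{div}_mX$ be the trace of $\nabla X$ on the plane $m$. Then
$$d(\iota_X\omega)(m)=(L_X\omega)(m)=\operatorname{div}_mX+\langle\nabla_X\omega,m\rangle .$$
Since $\nabla_X\omega$ is self-dual and $|\omega|$ is constant, the last term is $\frac12\langle\nabla_X\omega,\omega\rangle=0$. Hence $\lambda$ is a stationary varifold:
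$$\int\operatorname{div}_mX\,d\lambda(y,m)=0\quad\text{for all }X. \tag{1}$$

**Step 1. The density.** This step is the usual monotonicity formula. Fix a smooth nonincreasing function $\phi$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. With $\phi$ and $\phi'$ evaluated at $\rho/r$, set
$$f_r(x)=r^{-2}\int\phi\,d\lambda(y,m),\qquad D_r(x)=r^{-2}\int\frac\rho r\,|\phi'|\,\nu^2\,d\lambda(y,m).$$
Since $\nabla(\rho\nabla\rho)=\mathrm{Id}+O(\rho^2)$,
$$\operatorname{div}_m(\phi\,\rho\nabla\rho)=\big(2+O(r^2)\big)\phi+\frac\rho r\,\phi'\,(1-\nu^2).$$
So (1) gives
$$r\,\partial_rf_r=-r^{-2}\int\Big(2\phi+\frac\rho r\phi'\Big)d\lambda=D_r+O(r^2)f_r .$$
Thus $\partial_r(e^{Cr^2}f_r)\ge D_r/r\ge0$ for a suitable $C$. It follows that the $f_r$ are uniformly bounded and converge pointwise, as $r\to0$, to a bounded Borel function $\theta\ge0$. Since $\mu(B_s(x))\le4s^2f_{2s}(x)$ for small $s$,
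$$\mu(B_s(x))\le Cs^2\ \text{ for all }s>0,\qquad \mu(B_s(x))=o(s^2)\ \text{ as }s\to0\text{ if }\theta(x)=0. \tag{2}$$
It also follows that $\int_0^{r_0}D_r(x)\,dr/r\le C$. Integrating in $x$, and using $\int_0^{r_0}dr/r=\infty$, we find a sequence $r_k\to0$ with
$$\int D_{r_k}\,d\mu\longrightarrow0. \tag{3}$$

**Step 2. The self-intersection number.** Define a smooth 2-form by $\alpha_t(y)=\int K_t(y,x)\ell\,d\lambda(x,\ell)$. The heat flow preserves cohomology classes, so for every closed 2-form $\gamma$,
$$\int_M\gamma\wedge*\alpha_t=\int(e^{-t\Delta}\gamma)(\ell)\,d\lambda=[\gamma]\cdot[\lambda].$$
Taking $\gamma$ exact shows that $*\alpha_t$ is closed. Taking $\gamma$ arbitrary then shows that $*\alpha_t$ represents $[\lambda]$. Therefore
$$[\lambda]^2=\iint\langle *K_t(y,x)\ell,\,m\rangle\,d\lambda\,d\lambda .$$
Because $\ell^+=\omega_x/2$ and $m^+=\omega_y/2$,
$$\langle*\Pi\ell,m\rangle=2\langle\Pi\ell^+,m^+\rangle-\langle\Pi\ell,m\rangle=\tfrac12\delta^2-\tfrac14|\Pi\omega_x-\omega_y|^2=\tfrac12\delta^2+O(\rho^2).$$
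Now apply (H) with $t=r^2$, and use $(r^2+\rho^2)e^{-\rho^2/4r^2}\le Cr^2e^{-\rho^2/8r^2}$. We obtain
$$[\lambda]^2=\frac1{32\pi^2r^4}\iint_{\rho<r_0}e^{-\rho^2/4r^2}\delta^2\,d\lambda\,d\lambda+O\Big(\int h_r\,d\mu\Big)+O(r^2), \tag{4}$$
where
$$h_r(x)=r^{-2}\int e^{-\rho^2/8r^2}d\mu(y)=\int_0^\infty r^{-2}\mu\big(B_{r\sqrt{8s}}(x)\big)\,e^{-s}\,ds .$$
By (2), the $h_r$ are uniformly bounded, and $h_r(x)\to0$ wherever $\theta(x)=0$. The first term on the right of (4) is nonnegative, so dominated convergence gives
$$\theta=0\ \ \mu\text{-almost everywhere}\quad\Longrightarrow\quad[\lambda]^2\ge0. \tag{5}$$
In every case, (4) shows that this first term is bounded. Hence
$$\iint_{\rho<r}\delta^2\,d\lambda\,d\lambda\le Cr^4. \tag{6}$$

**Step 3. The measure $\theta\lambda$ is a positive cycle.** Fix $(x,\ell)$ and a unit vector $\xi$ in the line $\ell$. The vector field $\Xi(y)=\Pi\xi$ on $B_{r_0}(x)$ satisfies $|\nabla\Xi|\le C\rho$. Since $\Xi\wedge\Pi\ell=0$,
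$$|\Xi^\perp|=|\Xi\wedge m|=|\Xi\wedge(m-\Pi\ell)|\le\delta .$$
By the first variation of length, moving $x$ in the direction $\xi$ changes $\rho$ at the rate $-\langle\nabla\rho,\Xi\rangle$. Thus
$$df_r(\xi)=-r^{-3}\int\phi'\,\langle\nabla\rho,\Xi\rangle\,d\lambda(y,m).$$
On the other hand,
$$\operatorname{div}_m(\phi\,\Xi)=r^{-1}\phi'\,\big(\langle\nabla\rho,\Xi\rangle-\langle(\nabla\rho)^\perp,\Xi^\perp\rangle\big)+O(r)\phi .$$
So (1) and the bound on $f_r$ give
$$|df_r(\xi)|\le r^{-3}\int|\phi'|\,\nu\,\delta\,d\lambda(y,m)+Cr .$$
Write $|df_r|_\ell$ for the norm of the restriction of $df_r$ to $\ell$. Integrate over $(x,\ell)$ and apply the Cauchy–Schwarz inequality. Since $\frac12<\rho/r<1$ wherever $\phi'\ne0$, we get
$$\int|df_r|_\ell\,d\lambda\le C\Big(r^{-4}\iint_{\rho<r}\delta^2\,d\lambda\,d\lambda\Big)^{1/2}\Big(\int D_r\,d\mu\Big)^{1/2}+Cr .$$
By (3) and (6), this tends to zero along $r_k$. For any 1-form $\beta$, the cycle $\lambda$ annihilates $d(f_{r_k}\beta)$. Hence
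$$\int\theta\,d\beta(\ell)\,d\lambda=\lim_k\int f_{r_k}\,d\beta(\ell)\,d\lambda=-\lim_k\int(df_{r_k}\wedge\beta)(\ell)\,d\lambda=0 .$$

**Step 4. Extremality.** Choose $L>\sup\theta$. By Step 3,
$$\lambda=(\theta/L)\lambda+(1-\theta/L)\lambda$$
is a sum of two positive cycles. As $\lambda$ is extreme, both are multiples of $\lambda$. So $\theta$ is constant $\mu$-almost everywhere. If the constant is zero, then $[\lambda]^2\ge0$ by (5).

Suppose the constant is positive. Since $\mu(B_r(x))\ge r^2f_r(x)$, the measure $\mu$ has positive 2-density almost everywhere. By (1) and (A), $\mu=\Theta\,\mathcal H^2|_S$ and $\lambda$ is carried by the tangent planes of $S$, which are therefore complex lines. At almost every $x\in S$, rescaling to the tangent plane gives
$$\theta(x)=\Theta(x)\int_{\mathbb R^2}\phi(|z|)\,dz .$$
So $\Theta$ is constant, and $\lambda/\Theta$ is integration over $S$ with multiplicity one and the complex orientation. By (R), this cycle is a sum of $J$-curves. ∎

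## 3. Proof of Theorem 2

Regard 2-forms as continuous functions on $P$. Suppose no form in $a$ tames $J$. Then the affine space of representatives of $a$ misses the open convex cone of strictly positive functions in $C^0(P)$.

By Hahn–Banach, some nonzero continuous functional is $\ge0$ on this cone and $\le0$ on the affine space. The first property makes it a nonnegative measure $\lambda$. The second forces it to vanish on exact forms. After scaling, we have $\lambda\in\mathcal K$ with $a\cdot[\lambda]\le0$. By Krein–Milman, we may take $\lambda$ to be extreme.

The intersection form has signature $(1,b^-)$, and $a$ lies in the same component of the positive cone as $[\omega]$. The reverse Cauchy–Schwarz inequality therefore gives
$$b^2\ge0\ \text{ and }\ b\cdot[\omega]>0\quad\Longrightarrow\quad a\cdot b>0. \tag{7}$$
By (7) and the hypothesis, $a$ is positive on every $J$-curve. So the second alternative of Proposition 3 gives $a\cdot[\lambda]>0$. So does the first, by (7) with $b=[\lambda]$. This is a contradiction. ∎

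## 4. Proof of Theorem 1

Put $a=[\omega_1]$. Two classes of positive square are never orthogonal when $b^+=1$. So by continuity $a\cdot[\omega_t]>0$ for all $t$.

**Claim.** *Let $J$ be compatible with some $\omega_t$. If every $J$-curve either has index $\ge0$ or is one of the $V_i$, then $a$ contains a form taming $J$.*

Indeed, $a\cdot V_i>0$ by hypothesis. If a $J$-curve $\Sigma$ of genus $g$ has index $\ge0$ and $\Sigma^2<0$, then
$$-1\ge\Sigma^2\ge c_1(\Sigma)+2g-2\ge g-1\ge-1 .$$
Equality holds throughout, so $\Sigma$ is an embedded sphere of square $-1$. By (E), $a\cdot\Sigma>0$. Theorem 2 now proves the Claim.

**Step 1. A form $\tau\in a$ for which $V$ is a configuration.** Take an $\omega_0$-compatible $J$ making all the $V_i$ holomorphic. Perturb it as in (T), with $U=M\setminus V$. The $V_i$ stay holomorphic, and they are the only $J$-curves that do not meet $U$. By the Claim, some $\sigma\in a$ tames $J$.

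We must pass from taming to compatibility. Let $Z$ be the finite set of points where components of $V$ meet, and choose disjoint coordinate balls $\{|z|<2\}$ centred at these points. On each ball write $\omega_0-\sigma=d\beta$ with $\beta(0)=0$. Put $\chi(z)=\phi(|z|^\varepsilon)$, with $\phi$ as in §2. Then $\chi=1$ near $0$ and $\chi=0$ for $|z|\ge1$. For $0<|z|\le1$ we have $|\beta|\le C|z|$ and $|d\chi|\le C\varepsilon/|z|$. Define $\tau=\sigma$ outside the balls, and on each ball set
$$\tau=\sigma+d(\chi\beta)=(1-\chi)\sigma+\chi\omega_0+O(\varepsilon).$$
Both $\sigma$ and $\omega_0$ are bounded below by a positive constant on $P$. So for small $\varepsilon$ the form $\tau\in a$ tames $J$, and it equals $\omega_0$ near $Z$.

Along $V\setminus Z$, split $TM=TV\oplus N$, where $N$ is the $\tau$-orthogonal complement of $TV$. Near $Z$, the structure $J$ is $\tau$-compatible and so preserves $N$. Define $J'=J$ on a small neighbourhood of $Z$ and on $TV$. Extend $J'$ compatibly with $\tau$, first over $N$ and then over $M$. Both extensions exist because the compatible complex structures on a symplectic vector space form a contractible space. Every $V_i$ is $J'$-holomorphic, so $V$ is a configuration in $(M,\tau)$.

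**Step 2. The form $\tau$ is isotopic to $\omega_1$.** Choose a generic $\omega_0$-compatible $J_0$ so close to $J$ that $\tau$ tames it. Choose a generic $\omega_1$-compatible $J_1$, and join the two by a path $J_t$ as in (T). By the Claim, for each $s\in[0,1]$ some $\sigma_s\in a$ tames $J_s$. We take $\sigma_0=\tau$ and $\sigma_1=\omega_1$.

Taming is an open condition, so $\sigma_s$ tames $J_t$ for all $t$ in a relatively open interval $I_s\ni s$. Shrink these intervals so that only $I_0$ contains $0$ and only $I_1$ contains $1$. Take a smooth partition of unity $\{\eta_s\}$ subordinate to a finite subcover, and put
$$\tau_t=\sum_s\eta_s(t)\,\sigma_s .$$
Each $\tau_t$ is closed, lies in $a$, and tames $J_t$. So $\tau_t$ is a smooth path of cohomologous symplectic forms from $\tau$ to $\omega_1$.

By Moser's theorem, there is a diffeomorphism $\psi$ isotopic to the identity with $\psi^*\omega_1=\tau$. The structure $\psi_*J'$ is $\omega_1$-compatible and makes every $\psi(V_i)$ holomorphic. ∎

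**Remark.** If $V=\emptyset$ and $[\omega_0]=[\omega_1]$, Step 2 applies with $\tau=\omega_0$. So the deformation-to-isotopy theorem for $b^+=1$ [M2, LL], an input to the original proof, is a by-product of this one.
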